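\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\BS}{\mathrm{BS}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
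\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title{Spherical Scissors Congruence, Triality, and Algebraic $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goncharov conjectured that the cohomology of the Sah algebra of spherical polytopes is an eigenspace of the algebraic $K$-theory of $\C$. We compare the two by means of a multiplicative Euler class. Assuming Beilinson--Soul\'e vanishing in lower weights, which is not needed in the top two degrees, we obtain a comparison map in every dimension. We show that it is surjective for $S^7$, and that in all dimensions it becomes surjective after multiplying by enough angles. As an unconditional application, we compute the first higher scissors congruence group of hyperbolic $3$-space rationally. It vanishes if and only if Beilinson--Soul\'e vanishing holds for $K_4$ in characteristic zero.
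\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cutting a spherical polytope into pieces and reassembling them preserves its volume. It also preserves its Dehn invariants, which record each face together with the solid angle at that face. The generalized form of Hilbert's third problem asks whether there are any further invariants. Sah \cite{Sah79} organized the Dehn invariants into the coproduct of a Hopf algebra, whose rationalization is
\[
	S = \bigoplus_{n \geq 0} \widetilde{\cP}(S^{2n-1}) \otimes \Q .
\]
We give the $n$-th summand \emph{weight} $n$. The weight $n$ part $D_n$ of the cobar complex of $S$ is the \emph{Dehn complex} of $S^{2n-1}$. It lies in degrees $1,\dots,n$, and $H^1(D_n)$ is the kernel of the Dehn invariant.

Let $K_d(F)^{(n)}$ be the weight $n$ Adams eigenspace of $K_d(F) \otimes \Q$, and put
\[
	\cK^i(n) = \big\{\, x \in K_{2n-i}(\C)^{(n)} \ \big|\ \bar x = (-1)^n x \,\big\}.
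\]
For example, $\cK^1(1) = U(1) \otimes \Q$ is the group of angles, and $\cK^i(n) = K_{2n-i}(\R)^{(n)}$ when $n$ is even.

\begin{conjecture}[Goncharov \cite{Gon}]\label{conj}
	For $1 \leq i \leq n$ there is an isomorphism $H^i(D_n) \cong \cK^i(n)$.
\end{conjecture}

The case of $S^3$ follows from work of Dupont, Parry and Sah \cite{DPS,Dup}. Goncharov constructed a map from left to right for polytopes with algebraic vertices. For arbitrary polytopes, Campbell and Zakharevich \cite{CZ} constructed homomorphisms
\[
	\theta \colon H_{2n-i}(O(2n);\det) \longrightarrow H^i(D_n),
\]
where $O(2n)$ is discrete. Klang, Kuijper, Malkiewich, Mehrle and Wittich \cite{KKMMW} lifted $S$ to a Hopf algebra spectrum, whose homotopy groups are the higher scissors congruence groups $\widetilde K_m(\cP^{S^{N-1}})$.

In this paper we connect these objects to algebraic $K$-theory through the motivic Euler class $e \colon H_{2n-i}(O(2n);\det) \to \cK^i(n)$. Write $\BS(n)$ for the statement that $\cK^i(k) = 0$ whenever $i \leq 0$ and $1 \leq k < n$. This is a part of the Beilinson--Soul\'e vanishing conjecture. We call a pair $(n,i)$ with $1 \leq i \leq n$ \emph{admissible} if $i \geq n-1$ or if $\BS(n)$ holds.

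\begin{lettertheorem}[Theorem \ref{thm:g}]\label{A}
	For every admissible pair there is a homomorphism $g \colon H^i(D_n) \to \cK^i(n)$ with $g \circ \theta = e$. These homomorphisms respect products.
\end{lettertheorem}

Our main results concern the image of $g$. The first is the surjective half of Conjecture \ref{conj} in dimension seven.

\begin{lettertheorem}[Theorem \ref{thm:triality}]\label{B}
	The Euler class $H_d(O(8);\det) \to K_d(\R)^{(4)}$ is surjective for $1 \leq d \leq 8$. Hence
	\[
		g \colon H^i(D_4) \longrightarrow K_{8-i}(\R)^{(4)}
	\]
	is surjective for $i = 3,4$, and it is surjective for all $i$ if Beilinson--Soul\'e vanishing holds in weights $2$ and $3$.
\end{lettertheorem}

\noindent The second is a stable form of surjectivity that holds in all dimensions.

\begin{lettertheorem}[Theorem \ref{thm:angles}]\label{C}
	Let $x \in \cK^i(k)$ with $1 \leq i \leq k$, and let $u_1,\dots,u_r \in U(1)$ with $r \geq k-i$. Then $x \cdot \{u_1,\dots,u_r\}$ is the Euler class of an element of the twisted homology of $O(2k+2r)$. It lies in the image of $g$ whenever $(k+r,i+r)$ is admissible. If $x \neq 0$ and the $u_j$ are generic, this product is nonzero.
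\end{lettertheorem}

The Beilinson--Soul\'e conjecture enters Theorem \ref{A} because the groups $\cK^i(n)$ with $i \leq 0$ correspond to \emph{higher} scissors congruence groups. In Section \ref{sec:app} we use this correspondence to study $K_1$. The following result has no hypotheses.

\begin{lettertheorem}[Theorems \ref{thm:sph} and \ref{thm:hyp}, Corollary \ref{cor:BS}]\label{D}
	There is an isomorphism and a surjection
	\[
		K_1(\cP^{H^3}) \otimes \Q \cong K_4(\C)^{(2),-},
		\qquad
		\widetilde K_1(\cP^{S^3}) \otimes \Q \twoheadrightarrow K_4(\C)^{(2),+},
	\]
	where the signs denote eigenspaces of complex conjugation. The group $K_1(\cP^{H^3})$ is torsion if and only if $K_4(F)^{(2)} = 0$ for every field $F$ of characteristic zero.
\end{lettertheorem}

\begin{remark}
	These results fall short of Conjecture \ref{conj}. We do not prove that $g$ is injective, and we cannot remove the angles from Theorem \ref{C} in general. In particular, we do not settle any case of the generalized Hilbert's third problem.
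\end{remark}

\begin{remark}
	Kupers, Rudenko and Sierra \cite{KRS,KRS2} study the analogue of Conjecture \ref{conj} for a Lie coalgebra built from general linear groups. They treat weight three over any field and all weights over number fields. The hyperbolic part of Theorem \ref{D} is a short consequence of their work. Their arguments start from the connectivity results for general linear groups in \cite{GKRW}, and do not apply directly to the compact groups of spherical geometry.
\end{remark}

The proof of Theorem \ref{B} has two steps. In Section \ref{sec:compact} we show that the even weight $K$-theory of $\R$ is carried by the stable homology of the compact orthogonal groups. The argument perturbs the Gram matrices of a flat bundle of indefinite forms. It is in the spirit of the work of Sah \cite{Sah86}, and of B\"okstedt, Brun and Dupont \cite{BBD} on forms of index one.

Stable classes have Pontryagin numbers but no Euler number, so by themselves they say nothing about polytopes. However, the groups $K_d(\R)^{(4)}$ with $d \leq 8$ already come from $O(8)$, and triality exchanges the second Pontryagin class of $\Spin(8)$ with combinations involving the Euler class. This is the second step, carried out in Section \ref{sec:surj}. It is an octonionic version of the classical use of $SU(2)$ for $S^3$. Half-spin representations were used in the opposite direction, to pass from manifolds to $K$-theory, in \cite{Gon}.

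Throughout, groups of real or complex points are discrete, and homology, Chow groups and motives have rational coefficients.

\section{The Dehn complex and the orthogonal groups}\label{sec:bar}

In this section we present the Dehn complex as a quotient of a model for the twisted homology of the orthogonal groups. This is a reformulation of results of Cathelineau \cite{Cat} and Campbell--Zakharevich \cite{CZ}.

\subsection{Minimal models}

By an \emph{algebra} we mean an associative differential graded algebra $A = \bigoplus_{n \geq 0} A_n$ over $\Q$, graded by weight, with $A_0 \simeq \Q$. Differentials raise degree and preserve weight. We write $BA$ for the bar construction.

We use the following standard facts \cite{BL}, which are proved by induction on the weight. Every algebra has a \emph{minimal model}, a quasi-isomorphism $(T(V),d) \to A$ from a tensor algebra on generators of positive weight with decomposable differential. The generators are $V^j \cong H^{j-1}(BA)$, and the quadratic part of $d$ is the reduced coproduct of $H^*(BA)$. Every morphism in the homotopy category of algebras is represented by a map of minimal models.

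\begin{lemma}\label{lem:ideal}
	In a minimal model $T(V)$, the ideal $I_V$ generated by $V^{\leq 0}$ is closed under $d$. Every map of minimal models $T(V) \to T(W)$ carries $I_V$ into $I_W$.
\end{lemma}

\begin{proof}
	If $v \in V^{\leq 0}$, then $dv$ is a sum of products of at least two generators, of total degree at most $1$. Each product therefore has a factor of degree at most $0$. For the second claim, any monomial of positive weight and degree at most $0$ has a factor of degree at most $0$.
\end{proof}

\subsection{The bar construction}

\begin{definition}
	Let $R_n$ be the complex of chains $C_*(O(2n);\det)$, regraded so that
	\[
		H^i(R_n) = H_{2n-i}(O(2n);\det).
	\]
	Block sum of matrices makes $R = \bigoplus_n R_n$ an algebra.
\end{definition}

\begin{proposition}\label{prop:bar}
	The bar construction $BR$ has no cohomology in positive degrees, and
	\[
		H^{-m}(BR)_n \cong \widetilde K_m(\cP^{S^{2n-1}}) \otimes \Q \qquad (m \geq 0).
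	\]
	The coalgebra $H^0(BR)$ is the Sah coalgebra $S$.
\end{proposition}

\begin{proof}
	Consider functors from the groupoid of finite-dimensional real inner product spaces to chain complexes, with Day convolution as in \cite[Section 3]{KKMMW}. Let $\mathfrak R(V)$ be the orientation line of $V$, placed in homological degree $-\dim V$. This is a monoid. Its homotopy colimit is the sum over all $N$ of the shifted complexes $C_*(O(N);\det)$. For odd $N$ the central element $-1$ acts on the coefficients by $-1$, so these summands are acyclic. Hence the homotopy colimit is quasi-isomorphic to $R$ as an algebra.

	The homotopy colimit is monoidal and commutes with the bar construction. The value of $B\mathfrak R$ at $V$ has one summand for each ordered orthogonal decomposition of $V$ into nonzero pieces, that is, for each strict flag from $0$ to $V$. It is therefore the reduced chain complex of the doubly suspended Tits complex of $V$, tensored with $\mathfrak R(V)$. By the Solomon--Tits theorem its homology is $\St(V) \otimes \det$, in degree $0$. It follows that
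	\[
		H^{-m}(BR)_n = H_m(O(2n);\St(\R^{2n}) \otimes \det),
	\]
	which is the stated $K$-group by \cite{Mal}.

	The coproduct of the bar construction cuts a flag at one of its members. It sends the apartment of a basis to
	\[
		\sum_A \sgn(A)\,[A] \otimes [\mathrm{pr}_{A^\perp}A^c],
	\]
	where $A$ runs over the subsets of the basis. This is the Dehn invariant \cite[Section 6]{KKMMW}.
\end{proof}

Fix a minimal model $T(V) \to R$. By Proposition \ref{prop:bar}, the generators lie in degrees at most $1$, and
\begin{equation}\label{eq:gens}
	V^1 = \bigoplus_{n \geq 1} S_n, \qquad V^0_n = \widetilde K_1(\cP^{S^{2n-1}}) \otimes \Q .
\end{equation}
The quotient $T(V)/I_V$ is $T(V^1)$. Its differential is quadratic for degree reasons, so it is the cobar complex $D = \bigoplus_n D_n$. We let $\theta \colon H^i(R_n) \to H^i(D_n)$ be induced by the quotient map. This is the edge map of the cobar spectral sequence, as in \cite{CZ}.

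\section{The Euler class as a map of algebras}\label{sec:euler}

The Euler class is multiplicative on direct sums. In this section we lift that identity to a map of algebras, and deduce Theorem \ref{A}.

\subsection{Characteristic classes}

We identify $K_d(\C)^{(n)}$ with the motivic cohomology group $H^{2n-d}(\C,\Q(n))$ by the Chern character. Let $G$ be a complex linear algebraic group and let $c \in \CH^n(BG)$. Restricting $c$ to the complex points of the simplicial scheme $B_\bullet G$ gives a homomorphism
\[
	\langle c,- \rangle \colon H_d(G(\C)) \longrightarrow K_d(\C)^{(n)} .
\]
This pairing is natural in $G$. If $\alpha$ has coproduct $\sum \alpha' \otimes \alpha''$, then
\begin{equation}\label{eq:mult}
	\langle cc',\alpha \rangle = \sum \pm \langle c,\alpha' \rangle \cdot \langle c',\alpha'' \rangle .
\end{equation}
In particular, a product of two classes of positive codimension vanishes on a primitive homology class.

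For $G$ connected and reductive, $\CH^*(BG)$ is the ring of Weyl invariant polynomials on a maximal torus \cite{EG}. The \emph{Euler class} $e \in \CH^n(BSO_{2n})$ is the polynomial $x_1 \cdots x_n$. It changes sign under $O_{2n}/SO_{2n}$, so $\langle e,- \rangle$ factors through $H_*(O(2n);\det)$.

\subsection{Multiplicativity}

We work in the symmetric monoidal $\infty$-category $\DM(\R)$ of rational motives \cite{CD}. Let $\TT = \Q(1) \otimes \chi$, where $\chi$ is the sign character of $\mathrm{Gal}(\C/\R)$. Then $H^i(\R,\TT^{\otimes n}) = \cK^i(n)$.

\begin{definition}
	Let $N$ be the algebra obtained by applying $\Hom(\Q,-)$ to the free associative algebra on $\TT[2]$, placed in weight $1$. We regrade it as we did $R$, so that $H^i(N_n) = \cK^i(n)$.
\end{definition}

\begin{proposition}\label{prop:euler}
	There is a map of algebras $R \to N$ that induces the Euler class on cohomology.
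\end{proposition}

\begin{proof}
	Let $O_{2n}$ be the real group scheme of the definite form. Let $E_n$ be the motive of $B_\bullet O_{2n}$ with coefficients twisted by $\det$. Block sum makes $E = \bigoplus_n E_n$ an associative algebra in weight-graded motives. Taking real points gives a map of algebras from $R$ to $\Hom(\Q,E)$, after regrading.

	We first compute $E_n$. The motive of $BSO_{2n}$ is the Weyl coinvariants of the motive of $B(SO_2^n)$. This can be checked over $\C$, where it follows from the Leray--Hirsch theorem for the flag bundle. The motive of $BSO_2$ is $\bigoplus_{j \geq 0} \TT[2]^{\otimes j}$, and a reflection acts on the $j$-th summand by $(-1)^j$. Therefore
	\[
		E_1 = \bigoplus_{j \text{ odd}} \TT[2]^{\otimes j},
	\]
	and multiplication identifies $E_n$ with $\Sym^n E_1$.

	Call a motive \emph{$n$-effective} if it lies in the localizing subcategory generated by the $M(X)(n)$ with $X$ smooth. We have shown that $E_n$ is the sum of $\TT[2]^{\otimes n}$ and an $(n+1)$-effective motive. There are no nonzero maps from $(n+1)$-effective motives to $\TT[2]^{\otimes n}$, because motivic cohomology vanishes in negative weights.

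	The graded motives whose weight $n$ part is $n$-effective for every $n$ form a monoidal subcategory. Those whose weight $n$ part is $(n+1)$-effective form a tensor ideal in it. Let $L$ be the localization that kills this ideal. Then $E \to LE$ is a map of algebras \cite[Section 2.2.1]{Lur}, and $(LE)_n = \TT[2]^{\otimes n}$. Multiplication $(LE)_1^{\otimes n} \to (LE)_n$ is an equivalence, so $LE$ is free on $\TT[2]$.

	Applying $\Hom(\Q,-)$ gives the map $R \to N$. The projection $E_n \to \TT[2]^{\otimes n}$ restricts to $x_1 \cdots x_n$ on the torus, so it is the Euler class.
\end{proof}

\subsection{The comparison map}

Fix a minimal model $T(W) \to N$, and represent the map of Proposition \ref{prop:euler} by $f \colon T(V) \to T(W)$.

\begin{lemma}\label{lem:W}
	The space $W_k$ lies in degrees at most $k$, and $W_1$ lies in degree $1$. If $\BS(n)$ holds, then $W_k$ lies in positive degrees for all $k < n$.
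\end{lemma}

\begin{proof}
	Filtering $BN$ by length shows that $W_k^j$ is built from subquotients of the groups
	\[
		\cK^{i_1}(k_1) \otimes \dots \otimes \cK^{i_r}(k_r),
		\qquad \sum k_a = k, \quad \sum (i_a-1) = j-1 .
	\]
	Now use that $\cK^i(k) = 0$ for $i > k$, and that $\cK^i(1) = 0$ for $i \neq 1$.
\end{proof}

\begin{theorem}\label{thm:g}
	For admissible $(n,i)$ there are homomorphisms $g \colon H^i(D_n) \to \cK^i(n)$, compatible with products, such that $g \circ \theta = e$.
\end{theorem}

\begin{proof}
	By Lemma \ref{lem:ideal}, $f$ induces a map of algebras $D = T(V)/I_V \to T(W)/I_W$. It remains to show that
	\[
		\cK^i(n) = H^i(T(W)_n) \longrightarrow H^i(T(W)/I_W)_n
	\]
	is an isomorphism. This holds if $(I_W)_n$ lies in degrees less than $i$.

	A monomial in $I_W$ has a factor of degree at most $0$. By Lemma \ref{lem:W}, that factor has weight at least $2$, and every other factor has degree at most its weight. So $(I_W)_n$ lies in degrees at most $n-2$, which settles the case $i \geq n-1$. If $\BS(n)$ holds, then $(I_W)_n = W_n^{\leq 0}$ lies in degrees at most $0$.
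\end{proof}

\section{From general linear groups to compact groups}\label{sec:compact}

To produce polytopes from $K$-theory we need flat bundles with compact structure group. In this section we construct them in the stable range. Let $\F$ be $\R$ or $\C$, and write $U_N(\F)$ for $O(N)$ or $U(N)$ respectively.

\subsection{Lifting flat bundles}

For a symmetric monoidal groupoid $\mathcal G$, recall Quillen's category $\mathcal G^{-1}\mathcal G$ \cite{Gra}. Its objects are pairs $(A,B)$. A morphism $(A,B) \to (A',B')$ is an isomorphism class of an object $Q$ together with isomorphisms $A \oplus Q \cong A'$ and $B \oplus Q \cong B'$.

Let $\mathcal V$ be the groupoid of finite-dimensional $\F$-vector spaces, and let $\mathcal U$ be the groupoid of finite-dimensional Hilbert spaces over $\F$. The classifying space of $\mathcal V^{-1}\mathcal V$ is $\Z \times B\GL(\F)^+$. By the group completion theorem, each component of the classifying space of $\mathcal U^{-1}\mathcal U$ has the homology of $U_\infty(\F)$.

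\begin{proposition}\label{prop:gram}
	Let $X$ be a finite complex, and let $\mathcal E$ be a flat bundle on $X$ of nondegenerate Hermitian forms of negative index $q$. Suppose that a maximal negative definite subbundle of $\mathcal E$ is topologically trivial. Then the map $X \to B(\mathcal V^{-1}\mathcal V)$ classifying $[\mathcal E] - q$ lifts, up to homotopy, to $B(\mathcal U^{-1}\mathcal U)$.
\end{proposition}

\begin{proof}
	We may assume that $X$ is a finite union of lattice cubes in some $\R^m$. Refining the lattice and using the standard triangulation of a cube gives arbitrarily fine triangulations of $X$, in which the number of edges at a vertex is uniformly bounded.

	Choose continuous sections $s_1,\dots,s_q$ of $\mathcal E$ with $\langle s_a,s_b \rangle = -\delta_{ab}$. Define a Hermitian matrix $\Delta$, indexed by pairs $(v,a)$ with $v$ a vertex and $1 \leq a \leq q$, as follows. If $v$ and $w$ are equal or adjacent, put
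	\[
		\Delta_{(v,a),(w,b)} = -\delta_{ab} - \langle s_a(v),s_b(w) \rangle ,
	\]
	using parallel transport along the edge. All other entries are zero. As the triangulation gets finer the entries tend to zero uniformly, and each row has a bounded number of nonzero entries. We may therefore assume that $\|\Delta\| < \tfrac12$.

	Both $\tfrac12 I + \Delta$ and $\tfrac12 I$ are then positive definite. So they are the Gram matrices of two bases $(t_{v,a})$ and $(t'_{v,a})$ of a Hilbert space $H$. Let $\F^q_-$ be negative definite, with a basis $(e_a)$ whose Gram matrix is $-I$. Consider the flat bundles
	\[
		\mathcal F = \mathcal E \oplus \underline H,
		\qquad
		\mathcal F' = \underline{\F}^q_- \oplus \underline H,
	\]
	both of negative index $q$. For a simplex $\sigma$, write $\mathcal F_\sigma$ and $\mathcal F'_\sigma$ for their spaces of flat sections over $\sigma$. Let $P_\sigma \subseteq \mathcal F_\sigma$ be spanned by the vectors $s_a(v) + t_{v,a}$ with $v \in \sigma$. Let $P'_\sigma \subseteq \mathcal F'_\sigma$ be spanned by the vectors $e_a + t'_{v,a}$ with $v \in \sigma$.

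	Both spanning sets are linearly independent. By the choice of $\Delta$ they have the same Gram matrix, with entries $-\delta_{ab} + \tfrac12 \delta_{vw}\delta_{ab}$. We obtain isometries $P_\sigma \cong P'_\sigma$ that are compatible with passing to faces.

	The vectors at a single vertex have Gram matrix $-\tfrac12 I$, so they span a maximal negative definite subspace. It follows that $P_\sigma$ and $P'_\sigma$ are nondegenerate, and that their orthogonal complements $C_\sigma$ and $C'_\sigma$ are positive definite. If $\sigma \subseteq \tau$, then
	\[
		C_\sigma = C_\tau \oplus (P_\tau \ominus P_\sigma),
		\qquad
		C'_\sigma = C'_\tau \oplus (P'_\tau \ominus P'_\sigma),
	\]
	and the two added summands are canonically isometric Hilbert spaces. Hence $\sigma \mapsto (C_\sigma,C'_\sigma)$ is a functor from the opposite of the face poset of $X$ to $\mathcal U^{-1}\mathcal U$.

	After forgetting the forms, adding $P_\sigma \cong P'_\sigma$ is a natural transformation from this functor to $\sigma \mapsto (\mathcal F_\sigma,\mathcal F'_\sigma)$. The latter classifies $[\mathcal E] - q$.
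\end{proof}

Let $\dagger$ be the involution of $K_*(\F)$ induced by the conjugate inverse transpose. On $K_d(\F)^{(k)}$ it is $(-1)^k$ times complex conjugation.

\begin{corollary}\label{cor:stable}
	Let $d \geq 1$ and let $x \in K_d(\F) \otimes \Q$ satisfy $x^\dagger = x$. Then the Hurewicz image of $x$ in $H_d(\GL(\F))$ comes from $H_d(U_\infty(\F))$.
\end{corollary}

\begin{proof}
	Choose a flat bundle $\mathcal L$ on a finite connected complex $X$, and a class $z \in H_d(X)$ that it carries to the Hurewicz image of $x$. The rational Chern or Pontryagin classes of a flat bundle vanish. So for some $m \geq 1$, the sum $\mathcal M$ of $\mathcal L^{\oplus m}$ and a trivial flat bundle is topologically trivial.

	Give $\mathcal E = \mathcal M \oplus \overline{\mathcal M}^{\,*}$ the hyperbolic form. The graph of the negative of a Hermitian metric on $\mathcal M$ is a maximal negative definite subbundle, and it is isomorphic to $\mathcal M$. Thus Proposition \ref{prop:gram} applies to $\mathcal E$. The classifying map of $\mathcal E$ is that of $\mathcal L$ followed by the self-map $m(1+\dagger)$ of $B\GL(\F)^+$. It therefore sends $z$ to the Hurewicz image of $2mx$.
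\end{proof}

\subsection{Prescribing Chern classes}

Sah's stability theorem \cite{Sah86} states that $H_d(U_N(\F)) \to H_d(U_{N+1}(\F))$ is surjective for $d \leq N$. We regard $U_N(\F)$ as a subgroup of $\GL_N(\C)$, with Chern classes $c_j \in \CH^j(B\GL_N)$.

\begin{proposition}\label{prop:chern}
	Let $x \in \cK^i(k)$, put $d = 2k-i$, and suppose $1 \leq k \leq d \leq N$. There is a class $\alpha \in H_d(U(N))$ such that $\langle c_k,\alpha \rangle = x$, and such that all products of two or more Chern classes vanish on $\alpha$. If $k$ is even, there is such a class in $H_d(O(N))$.
\end{proposition}

\begin{proof}
	We have $x^\dagger = x$, and for even $k$ we may regard $x$ as a class over $\R$. By Corollary \ref{cor:stable} and Sah's theorem, the Hurewicz image of $x$ comes from a class $\alpha \in H_d(U_N(\F))$. The Hurewicz image is primitive and Chern classes are stable, so products vanish on $\alpha$ by \eqref{eq:mult}. Modulo products, $c_k$ equals $(-1)^{k-1}(k-1)!\,\ch_k$, and $\langle \ch_k,\alpha \rangle = x$. It remains to rescale $\alpha$.
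\end{proof}

\section{Surjectivity}\label{sec:surj}

We now convert the Chern classes of Proposition \ref{prop:chern} into Euler classes. We have two ways of doing so.

\subsection{Triality}

\begin{theorem}\label{thm:triality}
	Let $n \in \{2,4\}$. The Euler class
	\[
		e \colon H_d(O(2n);\det) \longrightarrow K_d(\R)^{(n)}
	\]
	is surjective for $1 \leq d \leq 2n$. Consequently $g \colon H^i(D_n) \to \cK^i(n)$ is surjective whenever $(n,i)$ is admissible.
\end{theorem}

\begin{proof}
	The target is zero for $d < n$, so let $n \leq d \leq 2n$ and $x \in K_d(\R)^{(n)}$. Take $\alpha \in H_d(O(2n))$ as in Proposition \ref{prop:chern}, with $k = n$ and $N = 2n$. Regard $\alpha$ as a class in $H_d(SO(2n))$ that is invariant under reflections. Then $\langle e,\alpha \rangle = 0$, since $e$ is anti-invariant. The surjection $\Spin(2n) \to SO(2n)$ has finite kernel, so $\alpha$ lifts uniquely to $H_d(\Spin(2n))$.

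	Write $p_j$ for the $j$-th elementary symmetric polynomial in $x_1^2,\dots,x_n^2$. The standard representation has $c_{2j} = (-1)^j p_j$.

	Suppose that $n = 4$. A half-spin representation is a homomorphism $\rho \colon \Spin(8) \to SO(8)$ of real algebraic groups. Its weights are the forms $\frac12(\pm x_1 \pm x_2 \pm x_3 \pm x_4)$ with an even number of minus signs. Choosing one weight from each opposite pair gives
	\begin{align*}
		\pm\rho^* e
		&= \tfrac1{16}\big((x_1+x_2)^2-(x_3+x_4)^2\big)\big((x_1-x_2)^2-(x_3-x_4)^2\big) \\
		&= \tfrac1{16}\big(p_1^2 - 4p_2 + 8e\big).
	\end{align*}
	Both $p_1^2$ and $e$ vanish on $\alpha$, and $\langle p_2,\alpha \rangle = x$. Hence $\langle e,\rho_*\alpha \rangle = \pm\frac14 x$.

	For $n = 2$, let $\rho \colon \Spin(4) \to SU(2) \subseteq SO(4)$ be a half-spin representation. Then
	\[
		\pm\rho^* e = \tfrac14 (x_1+x_2)^2 = \tfrac14(p_1 + 2e),
	\]
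	and again $\langle e,\rho_*\alpha \rangle = \pm\frac14 x$.

	In both cases the image of $\rho_*\alpha$ in $H_d(O(2n);\det)$ has Euler class a nonzero multiple of $x$. The last claim follows from $g \circ \theta = e$.
\end{proof}

Taking $i = 1$ and assuming $\BS(4)$, we see that every element of $K_7(\R)^{(4)}$ is represented by a rational combination of polytopes in $S^7$ with vanishing Dehn invariant.

\subsection{Multiplying by angles}

\begin{theorem}\label{thm:angles}
	Let $x \in \cK^i(k)$ with $1 \leq i \leq k$, let $r \geq k-i$, and let $u_1,\dots,u_r \in U(1)$. Put $n = k+r$. Then $x \cdot \{u_1,\dots,u_r\}$ lies in the image of
	\[
		e \colon H_{2n-i-r}(O(2n);\det) \longrightarrow \cK^{i+r}(n).
	\]
	It therefore lies in the image of $g$ when $(n,i+r)$ is admissible. The product is nonzero if $x \neq 0$ and the $u_j$ are algebraically independent over a field of definition of $x$.
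\end{theorem}

\begin{proof}
	We have $d = 2k-i \leq n$, so Proposition \ref{prop:chern} gives $\alpha \in H_d(U(n))$ with $\langle c_k,\alpha \rangle = x$. Let $\beta = u_1 \wedge \dots \wedge u_r \in H_r(U(1))$. Consider the homomorphism
	\[
		\mu \colon U(n) \times U(1) \longrightarrow SO(2n), \qquad (A,u) \longmapsto uA .
	\]
	If $y$ is the first Chern class of the second factor, then
	\[
		\pm\mu^* e = \prod_{a=1}^n (x_a + y) = \sum_{j=0}^n c_j\, y^{n-j}.
	\]

	The pairing $\langle y,- \rangle$ is zero except on $H_1(U(1))$, where it sends $u$ to $\{u\}$. By \eqref{eq:mult}, $\langle y^s,\beta \rangle$ is zero for $s \neq r$ and equals $\pm r!\,\{u_1,\dots,u_r\}$ for $s = r$. Only the term $j = k$ survives, and
	\[
		\langle e,\mu_*(\alpha \times \beta) \rangle = \pm r!\; x \cdot \{u_1,\dots,u_r\}.
	\]

	For the last claim, suppose $x$ is defined over $F$. The iterated tame symbol of the product over $F(u_1,\dots,u_r)$ is $\pm x$. So the product is nonzero over that field. It remains nonzero over $\C$, because rational $K$-theory injects under field extensions.
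\end{proof}

\section{Application: the first higher scissors congruence group}\label{sec:app}

The degree $d = 2n$ in Theorem \ref{thm:triality} lies just outside the range of the Dehn complex. It gives information about $K_1$ instead.

\subsection{Spheres}

\begin{theorem}\label{thm:sph}
	There is a surjection $\widetilde K_1(\cP^{S^3}) \otimes \Q \to K_4(\R)^{(2)}$. If $\BS(4)$ holds, there is also a surjection $\widetilde K_1(\cP^{S^7}) \otimes \Q \to K_8(\R)^{(4)}$.
\end{theorem}

\begin{proof}
	Let $n \in \{2,4\}$. The statement $\BS(2)$ is true, so $\BS(n)$ holds in both cases. By Lemma \ref{lem:W}, the decomposable elements of $T(W)_n$ have degree at least $2$. Hence $\cK^0(n) = H^0(T(W)_n) = W_n^0$.

	It follows that $f$ kills the decomposable elements of $T(V)_n^0$. By Theorem \ref{thm:triality}, $f$ is surjective on $H^0$ in weight $n$. So $f \colon V_n^0 \to W_n^0$ is surjective, and we conclude by \eqref{eq:gens}.
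\end{proof}

\subsection{Hyperbolic space}

Let $\Gamma = \PGL_2(\C)$, and let $\Gamma_0 \subseteq \Gamma$ be the normalizer of the diagonal torus.

\begin{lemma}\label{lem:hyp}
	For $m \geq 0$ we have $K_m(\cP^{H^3}) \otimes \Q \cong H_{m+3}(\Gamma,\Gamma_0)^-$.
\end{lemma}

\begin{proof}
	Let $G$ be the isometry group of $H^3$, with orientation character $\epsilon$. Let $G_0$ be the stabilizer of the geodesic $\ell$ from $0$ to $\infty$. These groups are obtained from $\Gamma$ and $\Gamma_0$ by adjoining complex conjugation. So the right-hand side is $H_{m+3}(G,G_0;\epsilon)$. The left-hand side is $H_m(G;\Pt(H^3))$ by \cite{Mal}, where $\Pt$ is the group of polytopes modulo subdivision.

	The polytopal chains on $H^3$ form a resolution of $\Q$ \cite[Chapter 3]{Dup}. Its $j$-th term is the sum of the groups $\Pt(U) \otimes \mathrm{or}(U)$ over the $j$-dimensional subspaces $U$. The same is true of the chains on $\ell$. Twist both resolutions by $\epsilon$, and compare their homology term by term using Shapiro's lemma.

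	For $j = 0$ the homology vanishes on both sides, since the stabilizers $O(3)$ and $O(1) \times O(2)$ contain a central element that reverses orientation. For $j = 1$ the two sides agree, since $G$ is transitive on geodesics. For $j = 2$ the homology vanishes, since the reflection in a plane is central in the stabilizer of that plane and acts by $-1$. Only the term $j = 3$ contributes to the relative homology, and it contributes $H_m(G;\Pt(H^3))$ in degree $m+3$.
\end{proof}

We need the following results of \cite{GKRW} and \cite{KRS}. There is a rank spectral sequence converging to $K_d(\C) \otimes \Q$, whose term $E^1_{n,d}$ is the $E_\infty$-homology of the general linear groups in rank $n$ and degree $d$. Its differentials go from bidegree $(n,d)$ to $(n-r,d-1)$, and it is compatible with the duality involution $A \mapsto (A^T)^{-1}$. Moreover:
\begin{enumerate}
	\item $E^1_{1,d} = \Lambda^d\C^\times \otimes \Q$, and duality acts on it by $(-1)^d$;
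	\item $E^1_{n,d} = 0$ for $n \geq 2$ and $d \leq 2n-2$;
	\item duality acts on $E^1_{n,2n-1}$ by $(-1)^n$.
\end{enumerate}

\begin{theorem}\label{thm:hyp}
	There is an isomorphism $K_1(\cP^{H^3}) \otimes \Q \cong K_4(\C)^{(2),-}$.
\end{theorem}

\begin{proof}
	By Lemma \ref{lem:hyp}, it suffices to identify $H_4(\Gamma,\Gamma_0)$ with $K_4(\C)^{(2)}$ compatibly with complex conjugation.

	Consider the duality-invariant part of the spectral sequence in degree $4$. It converges to $K_4(\C)^{(2)} \oplus K_4(\C)^{(4)}$, and by (2) only ranks $1$ and $2$ contribute. The image of rank $1$ is spanned by Milnor symbols, so it is $K_4(\C)^{(4)}$ \cite{Sus}. A differential out of $E_{2,4}$ lands in $E_{1,3}$, and a differential into it comes from $E_{3,5}$. Duality acts by $-1$ on both of these, by (1) and (3). Hence $K_4(\C)^{(2)}$ is the invariant part of $E^1_{2,4}$.

	In rank $2$, the $E_\infty$-homology is the homology of $\GL_2(\C)$ relative to the monomial matrices. The surjection $\GL_2(\C) \to \Gamma \times \C^\times$ given by projection and determinant has finite kernel. Thus
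	\[
		E^1_{2,*} = H_*(\Gamma,\Gamma_0) \otimes \Lambda^*\C^\times .
	\]
	Duality acts on $\Gamma$ as conjugation by an element of $\Gamma_0$, and on $\C^\times$ by inversion. By (2), $H_d(\Gamma,\Gamma_0) = 0$ for $d \leq 2$. So the invariant part of $E^1_{2,4}$ is $H_4(\Gamma,\Gamma_0)$. All of these identifications commute with automorphisms of $\C$.
\end{proof}

\subsection{Beilinson--Soul\'e vanishing}

It remains to see that a single eigenspace of $K_4(\C)^{(2)}$ detects whether the whole group vanishes.

\begin{lemma}\label{lem:eigen}
	If one of the two eigenspaces of complex conjugation on $K_4(\C)^{(2)}$ is zero, then $K_4(F)^{(2)} = 0$ for every field $F$ of characteristic zero.
\end{lemma}

\begin{proof}
	Rational $K$-theory commutes with filtered colimits and injects under field extensions. So it suffices to take a smooth connected variety $X$ over $\overline\Q \subseteq \C$ and a class $x \in K_4(X)^{(2)}$, and to show that $x$ vanishes at the generic point.

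	Let $\bar X$ be the conjugate variety, with the conjugate class $\bar x$. The points $(z,\bar z)$ form a totally real submanifold of half dimension in $X(\C) \times \bar X(\C)$. It meets each proper closed subvariety in a set of measure zero. Only countably many subvarieties are defined over $\overline\Q$, so some $(z,\bar z)$ is a generic point of $X \times \bar X$.

	By hypothesis $x(z) = \pm\bar x(\bar z)$. Hence $\mathrm{pr}_1^*x = \pm\mathrm{pr}_2^*\bar x$ on a dense open subset of $X \times \bar X$. Restricting to $X \times \{w\}$, for a general $w \in \bar X(\overline\Q)$, shows that $x$ is generically pulled back from $K_4(\overline\Q) \otimes \Q$. This group is zero by Borel's theorem \cite{Bor}.
\end{proof}

\begin{corollary}\label{cor:BS}
	The group $K_1(\cP^{H^3})$ is torsion if and only if $K_4(F)^{(2)} = 0$ for every field $F$ of characteristic zero. The same vanishing holds if $\widetilde K_1(\cP^{S^{2n-1}})$ is torsion for a single $n \geq 2$.
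\end{corollary}

\begin{proof}
	The first claim combines Theorem \ref{thm:hyp} and Lemma \ref{lem:eigen}.

	For the second, the rational homotopy groups of the spectral Sah algebra form a graded-commutative Hopf algebra \cite{KKMMW}, which is connected for the weight grading. It is therefore a free graded-commutative algebra. So multiplication by the class of an arc whose length is not in $\pi\Q$ is injective, and $\widetilde K_1(\cP^{S^3}) \otimes \Q$ embeds in $\widetilde K_1(\cP^{S^{2n-1}}) \otimes \Q$. Now apply Theorem \ref{thm:sph} and Lemma \ref{lem:eigen}.
\end{proof}

\end{document}
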